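\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cR}{\mathcal R}
\newcommand{\bB}{\mathbf B}
\newcommand{\bK}{\mathbf K}
\newcommand{\smin}{\operatorname{smin}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\begin{document}
\title{A stably universal Weinstein manifold of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n$ we construct one Weinstein manifold $U$ of finite type and one product of spheres $Q$ such that $V\times T^*Q$ has an exact codimension zero embedding into $U$ for every $2n$-dimensional finite type Weinstein manifold $V$ with stably trivial tangent bundle. One can take for $U$ an affine Fermat hypersurface. In particular a single Weinstein manifold contains $L\times Q$ as an exact Lagrangian for all closed stably parallelisable $n$-manifolds $L$, and the finite dimensional representations of a single Chekanov-Eliashberg algebra compute the Floer cohomology of all closed exact Lagrangians in all such $V$.
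\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Throughout the article Liouville and Weinstein manifolds are of finite type, i.e.\ completions of compact domains, and may be disconnected. An \emph{exact embedding} is a codimension zero embedding which preserves the Liouville forms up to an exact form. Tangent bundles of symplectic manifolds are regarded as complex bundles. We write
$$M_k^N=\{z\in\C^N : z_1^k+\dots+z_N^k=1\}$$
for the affine Fermat hypersurface, with the Weinstein structure induced by $|z|^2$. Our goal is the following statement.

\begin{thm}\label{thm:main}
For every $n\ge1$ there are a Weinstein manifold $U$ with stably trivial tangent bundle and a closed manifold $Q$ with the following property: if $V$ is any Weinstein manifold of dimension $2n$ with stably trivial tangent bundle, then $V\times T^*Q$ has an exact embedding into $U$. One can take
$$Q=S^n\times(T^4\times S^m)^{2n+1},$$
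where $m$ is an absolute constant.
\end{thm}

The target can be made explicit at the price of one more sphere.

\begin{thm}\label{thm:fermat}
For every $n\ge 1$ there are integers $k,N$ and a product of spheres $Q$ such that $V\times T^*Q$ has an exact embedding into $M_k^N$ for every $V$ as in Theorem \ref{thm:main}.
\end{thm}

The point is that $U$, $Q$, $k$ and $N$ do not depend on $V$. The manifolds $V$ include all smooth affine complete intersections, all Milnor fibres of isolated hypersurface singularities and all exotic Weinstein structures on $\R^{2n}$. The hypothesis on $TV$ is necessary in Theorem \ref{thm:fermat}. Some stabilisation is necessary in both theorems, because the rank of the intersection form cannot drop under a codimension zero embedding. We make no attempt to minimise $Q$. One may think of these results as symplectic counterparts of Higman's theorem \cite{Higman} that one finitely presented group contains all the others.

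The closest earlier work we know is that of Lazarev \cite{Lazarev}. In dimension at least six he embeds any \emph{finite} collection of almost symplectomorphic Weinstein domains into one more such domain, and all of them into a Weinstein manifold with possibly infinitely many handles. His embeddings have Weinstein complements, and so are injective on middle-dimensional homology; no finite type target can be universal for embeddings of that kind. He also raises the question whether a Weinstein domain can contain closed exact Lagrangians of infinitely many homotopy types. On the rigid side, Ganatra and Siegel \cite{GS} obstruct exact embeddings between divisor complements in terms of degrees, and Seidel \cite{Seidel} restricts collections of disjoint Lagrangian spheres in the presence of a dilation.

Our starting point was the article \cite{CDG} by Chantraine, Dimitroglou Rizell and Ghiggini. They associate to a closed exact Lagrangian $L$ in a Weinstein domain a finite dimensional dg-module $V_L$ over the Chekanov-Eliashberg algebra $\mathcal A$ of the attaching link, and prove in characteristic two that
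\begin{equation}\label{eq:CDG}
HF^*(L_0,L_1)\cong H^*\operatorname{Rhom}_{\mathcal A}(V_{L_0},V_{L_1}).
\end{equation}
Behind this result, and behind the conjecture of Eliashberg, Ganatra and Lazarev \cite{EGL} that closed exact Lagrangians are \emph{regular} (i.e.\ have a Weinstein cobordism as complement), lies the question of how far a finite handle decomposition constrains closed exact Lagrangians. Theorem \ref{thm:fermat} says that, up to a fixed stabilisation, it need not constrain them at all.

\begin{cor}\label{cor:main}
Fix $n$ and let $M=M_k^N$ and $Q$ be as in Theorem \ref{thm:fermat}.
\begin{enumerate}
\item For every closed stably parallelisable $n$-manifold $L$, connected or not, $M$ contains an exact Lagrangian diffeomorphic to $L\times Q$. If $n\ge4$, then $\pi\times\pi_1(Q)$ is the fundamental group of a closed exact Lagrangian in $M$ for every finitely presented group $\pi$.
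\item Let $\mathcal A$ be the Chekanov-Eliashberg algebra of a handle decomposition of $M$, in characteristic two. Given closed exact Lagrangians $L_1,\dots,L_r$ in any $V$ as in Theorem \ref{thm:main}, there are finite dimensional $\mathcal A$-modules $V_1,\dots,V_r$ and ungraded isomorphisms
$$H^*\operatorname{Rhom}_{\mathcal A}(V_i,V_j)\cong HF^*(L_i,L_j)\otimes H^*(Q).$$
\item $M$ contains a closed connected oriented exact Lagrangian which is null-homologous, and therefore not regular.
\end{enumerate}
\end{cor}

The strategy is as follows. By polynomial approximation, $V\times T^*S^n$ embeds into $M^{2n+1}_k$ for some $k$ depending on $V$. The skeleton of $M_k^{2n+1}$ is assembled from stars with $k$ arms, so the real task is to fit stars with arbitrarily many arms, multiplied by a fixed closed manifold, into one compact space. That space is a Weinstein thickening of a branched manifold which carries infinitely many tori. The tori are periodic solutions of a linear recursion over $\F_4$, a variant of Ledrappier's shift \cite{Ledrappier}. They overlap themselves, but every overlap of two sheets has a single lowest corner. We design the branching at such corners so that any \emph{two} sheets can be pushed off each other. An additional circle factor then lets us treat each pair of sheets at its own values of the circle coordinate. The idea of confining double points by means of an auxiliary sphere is borrowed from the counterexample to the nearby Lagrangian conjecture in \cite{OAI}. Holomorphic curves play no role in the proofs of the two theorems.

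Section \ref{sec:tiling} contains the algebra. In Section \ref{sec:function} we turn the branched manifold into a branched Lagrangian. In Section \ref{sec:two} we separate two sheets, and in Section \ref{sec:all} all sheets at once. Section \ref{sec:U} constructs $U$. Section \ref{sec:fermat} deals with Fermat hypersurfaces and proves both theorems, and Section \ref{sec:cor} proves the corollary.

We will use three standard facts; see \cite[Chapter 11]{CE} for the first two.
\begin{itemize}
\item[(L1)] If a neighbourhood of the skeleton of a Liouville manifold $V$ has an exact embedding into a Liouville manifold, then so does $V$.
\item[(L2)] Homotopic Liouville domains have exact symplectomorphic completions.
\item[(L3)] For a family of symplectic submanifolds of an exact symplectic manifold, parallel transport in the symplectically orthogonal direction is an exact symplectomorphism wherever it is defined.
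\end{itemize}

\section{A linear tiling of $\R^4$}\label{sec:tiling}
Let $\F=\F_4$ and fix distinct elements $\alpha_1=0,\alpha_2,\alpha_3$ of $\F$. In the field $\F(t)$ put $T=t+t^{-1}$, $T_i=T+\alpha_i$, and $T^v=T_1^{v_1}T_2^{v_2}T_3^{v_3}$ for $v\in\Z^3$. Let
$$\cR=\F[t^{\pm1},T_1^{-1},T_2^{-1},T_3^{-1}],$$
and let $\mathcal P_e$ be the space of polynomials in $T$ of degree at most $e$.

We write $(x,q)\in\R^3\times\R$ and order $\R^3$ coordinatewise. A \emph{cube} is an open cell, of any dimension, of the standard cubulation of $\R^3$. We divide the $q$-axis into the intervals
$$J_j=[j-\tfrac14,j+\tfrac14],\qquad I_j=(j+\tfrac14,j+\tfrac34),\qquad j\in\Z.$$
A \emph{cell} is a product $\tau=\sigma\times K$ of a cube and one of these intervals. Its \emph{faces} are the cells $\sigma'\times K'$ where $\sigma'\subset\overline\sigma$ and $K'$ is either $K$ or, if $K=I_j$, one of $J_j,J_{j+1}$. The \emph{star} of a cell is the union of the cells having it as a face; it is an open set. Let $\mathcal S_\sigma$ be the span of the $T^v$ over the vertices $v$ of $\sigma$, and define
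$$\cR_{\sigma\times J_j}=\mathcal S_\sigma t^j+\mathcal S_\sigma t^{j+1},\qquad \cR_{\sigma\times I_j}=\cR_{\sigma\times J_j}+\cR_{\sigma\times J_{j+1}}.$$
A \emph{label} of $\tau$ is an $\F$-linear form on $\cR_\tau$. Labels restrict to faces, and are determined by their restrictions to the faces of the form $v\times J_j$ with $v$ a vertex.

For every linear form $a$ on $\cR$ take a copy of $\R^4$, called the \emph{sheet} $a$. The \emph{agreement set} of two sheets is the union of the cells on which they induce the same label; it is closed. Glue every two sheets along their agreement set. The group $\Z^4$ acts on the result, with $(v,j)$ acting on $\R^4$ by translation and on $\cR$ by multiplication by $T^vt^j$. We denote the quotient by $\bB$. Since a cell has finitely many labels, $\bB$ is a compact branched manifold over $T^4$.

\begin{lemma}\label{lem:extra}
Let $v$ be the largest vertex of a cube $\sigma$ and let $J$ be $J_j$ or $J_{j+1}$. Then
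$$\cR_{\sigma\times I_j}=\cR_{\sigma\times J}\oplus\F\cdot T\,T^vt^{j+1}.$$
\end{lemma}
\begin{proof}
If $\sigma$ has dimension $e$ and smallest vertex $v_0$, then $\mathcal S_\sigma=T^{v_0}\mathcal P_e$ and $T^{v-v_0}$ has degree $e$. Hence $\mathcal S_\sigma+T\mathcal S_\sigma=\mathcal S_\sigma\oplus\F\cdot TT^v$. The relation $t^{j+2}+t^j=Tt^{j+1}$ gives $\cR_{\sigma\times I_j}=\cR_{\sigma\times J}+T\mathcal S_\sigma t^{j+1}$. It remains to note that two consecutive powers of $t$ are independent over $\F(T)$.
\end{proof}

Thus a label of $\sigma\times I_j$ is the same as a label of $\sigma\times J$ together with a compatible label of $v\times I_j$.

\begin{dfn}
Let $\sigma_v=v+(-1,0)^3$. Two labels of $\sigma_v\times K$ form a \emph{corner pair} if they agree on $v\times K$ and differ on $(v-e_i)\times K$ for $i=1,2,3$. We say that the pair lies \emph{over} their common label of $v\times K$.
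\end{dfn}

Applying Lemma \ref{lem:extra} to $\sigma_v$ and to its three edges at $v$ gives the following.

\begin{cor}\label{cor:pairs}
Let $J$ be $J_j$ or $J_{j+1}$. Restriction is a bijection from the corner pairs over a label of $v\times I_j$ to the corner pairs over its restriction to $v\times J$.
\end{cor}

\begin{lemma}\label{lem:periodic}
Let $k=4^l+1$ with $l\ge2$. There are a sheet $a$ and a subgroup $\Gamma=\Gamma_0\times k\Z\subset\Z^4$ fixing it, with $G=\Z^4/\Gamma$ cyclic of odd order, such that the following holds. If $u\notin\Gamma$ and $R$ is a component of the agreement set of $a$ and $u\cdot a$, then $x$ is bounded on $R$, and there is $v_0\in\Z^3$ such that
\begin{itemize}
\item $x\ge v_0$ on $R$, and
\item if $(x,q)\in R$ and $v_0\le x'\le x$, then $(x',q)\in R$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\lambda\in\overline\F$ have order $k$ and put $\xi=\lambda+\lambda^{-1}$. Then $\xi\in\F_{4^l}$, because $\lambda^{4^l}=\lambda^{-1}$, and $\xi\notin\F$, because $\lambda\notin\F_{16}$. So $t\mapsto\lambda$ defines a surjection $\mathrm{ev}\colon\cR\to\F(\lambda)$. Let $a=\operatorname{Tr}_{\F(\lambda)/\F}\circ\,\mathrm{ev}$ and let $\Gamma$ be the kernel of $(v,j)\mapsto \mathrm{ev}(T^vt^j)$. The quotient $G$ is a subgroup of $\F(\lambda)^\times$, hence cyclic of odd order. As $k$ is prime to $4^l-1$, we have $\Gamma=\Gamma_0\times k\Z$.

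The form $d=a-u\cdot a$ is nonzero and factors through $\mathrm{ev}$. Let
$$Z_j=\{v\in\Z^3: d(T^vt^j)=d(T^vt^{j+1})=0\}.$$
Over $J_j$ (resp.\ $I_j$) the agreement set consists of the cubes with all vertices in $Z_j$ (resp.\ in $Z_j\cap Z_{j+1}$).

The monomials of the simplex $\Delta(v_0,r)=\{v\ge v_0:\sum_i(v-v_0)_i\le r\}$ span $T^{v_0}\mathcal P_r$. Suppose that this simplex lies in $Z_j$ and that $v\in Z_j$ is outside it and joined to it by an edge. Then $v$ lies in $\Delta(v_0,r+1)$ or in some $\Delta(v_0-e_i,r+1)$, and $T^v\notin T^{v_0}\mathcal P_r$. The span of the larger simplex has one more dimension, so that simplex lies in $Z_j$ too. On the other hand $r$ is bounded, because $\mathrm{ev}$ maps $T^{v_0}(\mathcal P_rt^j+\mathcal P_rt^{j+1})$ onto $\F(\lambda)$ when $r\ge l$. Hence the edge-connected components of $Z_j$ are simplices of bounded size.

If $v\in Z_j\cap Z_{j+1}$, Lemma \ref{lem:extra} applied to an edge shows that $v-e_i\in Z_j$ if and only if $v-e_i\in Z_{j+1}$. Descending from $v$, we see that its components in $Z_j$ and in $Z_{j+1}$ have the same smallest vertex. The lemma follows.
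\end{proof}

\section{A generating function on the branched manifold}\label{sec:function}
In this section we construct a function $z=\langle y,g\rangle+c$ on $\bB\times S^m$, where $y\in S^m$, $g\colon\bB\to\R^{m+1}$ and $c\colon\bB\to\R$. The graph of $dz$ will be our branched Lagrangian.

We start with a vector field. Fix an open round disc $\mathbb D$ in the unit sphere with closure in $(-\infty,0)^3$. The \emph{cone at} $v\in\Z^3$ is $\{v+r\hat x:\hat x\in\mathbb D,\ 0<r<\frac1{10}\}\subset\sigma_v$. Choose smooth functions, of period one in each variable, as follows:
\begin{itemize}
\item $\eta\colon\R\to\R$ is odd, $\eta(x)=x$ for $|x|\le\frac15$, and its only other zero modulo $1$ is a simple one at $\frac12$;
\item $\eta_4\colon\R\to\R$ is odd, equals $q-q_0$ near each $q_0\in\{0,\pm\frac14\}$, and vanishes on $[0.3,0.7]$;
\item $\chi\colon\R^3\to[0,1]$ equals $1$ near the planes $x_i\in\Z$ and vanishes on the part $r\ge\frac1{20}$ of the cones.
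\end{itemize}
Put
$$X=\mu\Big(\chi(x)\sum_{i}\eta(x_i)\partial_{x_i}+\eta_4(q)\partial_q\Big),\qquad \mu=1/\kappa,$$
where the integer $\kappa\ge4$ is so large that $|\nabla X|\le\frac14$.

\begin{dfn}
A function $f$ on $\bB$ is \emph{admissible} if it is $C^2$ on every sheet and, for every point of $\bB$, its restrictions to the sheets through that point have the same differential there and give the same smooth germ of $f-Xf$.
\end{dfn}

Define a smoothed minimum of $t_1,\dots,t_4\in(0,\infty]$, not all infinite, by $\sum_i\varpi(\smin/t_i)=1$. Here $\varpi$ is smooth, vanishes on $[0,\frac12]$, has positive derivative afterwards, and $\varpi(1)=1$. Then $\smin$ is homogeneous of degree one, lies between $\frac12\min$ and $\min$, and ignores the arguments larger than $2\min$. In particular its first derivatives are bounded.

The star of a cube $\sigma$ in $\R^3$ is a product of three intervals. On each such interval, and on each $I_j$, fix a smooth function which is the distance to the ends within $\frac15$ of them and is at least $\frac15$ elsewhere, compatibly with integer translations. Call these functions $t_1,t_2,t_3$ and $t_4$. Let $\zeta$ be a bump function which is $1$ on $[-0.35,0.35]$ and is supported in $(-0.4,0.4)$. On the stars of the respective cells define
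$$b_{\sigma\times I_j}=\smin(t_1,t_2,t_3,t_4)^\kappa,\qquad b_{\sigma\times J_j}=\zeta(q-j)\smin(t_1,t_2,t_3,\infty)^\kappa,$$
and extend by zero. Each $b_\tau$ is $C^2$, smooth on the star of $\tau$ and positive on $\tau$. It satisfies $Xb_\tau=b_\tau$ near the frontier of the star, since only small arguments matter there and these satisfy $Xt_i=\mu t_i$, while $X\zeta=0$.

Let $\R^{m+1}$ have an orthonormal basis made of one vector $\mathbf e_A$ for each $\Z^4$-orbit of labelled cells $A$, and one further vector $\mathbf e_0$. On the sheet $a$ set
$$g^0=\sum_\tau b_\tau\,\mathbf e_{a|\tau}.$$
By the properties just listed this is an admissible function on $\bB$. Two sheets have different values of $g^0$ on any cell $\tau$ where their labels differ, as one sees from the coefficient of either label of $\tau$.

Now we modify $g^0$ in the cones. By periodicity it suffices to work at $v=0$; we write $\sigma=\sigma_0$, $J=J_0$, $I=I_0$ and $x=r\hat x$. For each corner pair $\{A,B\}$ of $\sigma\times J$ choose a small disc $D_{AB}\subset\mathbb D$ and two distinct interior points $o_A,o_B\in D_{AB}$, the discs being pairwise disjoint. For the corner pairs of $\sigma\times I$ choose such data depending smoothly on $q\in I$, so that
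\begin{itemize}
\item for $q\le0.33$ and for $q\ge0.67$ they are the data of the restrictions to $\sigma\times J_0$ and $\sigma\times J_1$ respectively, and
\item for each $q$ the discs of the pairs over one label of $0\times I$ are disjoint.
\end{itemize}
This is possible by Corollary \ref{cor:pairs}, because configuration spaces of ordered points in $\mathbb D$ are connected. (This is why $x$ has three coordinates rather than two.)

Let $K(q)$ be the interval $J_j$ if $|q-j|\le0.33$, and the interval containing $q$ otherwise. Write $g^0_A$ for $g^0$ on the labelled cell $A$. There is $a_0>0$ such that, on the part $r\le\frac1{20}$ of the cone,
\begin{equation}\label{eq:bounds}
b_{\sigma\times K(q)}\ge a_0r^\kappa,\qquad a_0\le n_{AB}\le a_0^{-1},\qquad|\partial_{\hat x}n_{AB}|\le a_0^{-1},
\end{equation}
where $n_{AB}=r^{-\kappa}|g^0_A-g^0_B|$ and $\{A,B\}$ is any corner pair. Indeed all $|x_i|$ are comparable to $r$ there, and the terms of $g^0_A-g^0_B$ coming from the vertex $0$ cancel.

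Choose a function $\gamma\ge0$ of the spherical distance, constant near $0$, with $\gamma(0)>a_0^{-1}$ and with $\gamma'<-a_0^{-1}$ wherever $a_0\le\gamma\le a_0^{-1}$. We take its support so small that $\gamma_A=\gamma(\operatorname{dist}(\hat x,o_A))$ and $\gamma_B$ have disjoint supports inside $D_{AB}$. Let $\epsilon>0$ be small. Choose a smooth $\beta_{AB}(\hat x,q)\in[0,1-\epsilon]$ supported in $D_{AB}$ and equal to $1-\epsilon$ on these two supports; like the discs, it is to depend only on the restricted pair, and not on $q$, where $|q-j|\le0.33$. Let $\vartheta(r)$ be a cut-off function equal to $1$ for $r\le\frac1{20}$ and to $0$ for $r\ge\frac1{10}$. On the labelled cell $A$ put
$$g=g^0_A+\frac{\vartheta}2\sum_B\beta_{AB}\,(g^0_B-g^0_A),\qquad c=\epsilon\,\vartheta\, r^\kappa\sum_B\gamma_A ,$$
where the sums are over the corner pairs $\{A,B\}$ containing $A$, each with its own $\gamma_A$. Outside the cones $g=g^0$ and $c=0$. In words, the two members of a corner pair almost meet in a thin wedge, and there each of them in turn is lifted above the other.

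\begin{lemma}
The functions $g$ and $c$ are admissible.
\end{lemma}
\begin{proof}
The functions $\vartheta\beta_{AB}$ and $\vartheta\gamma_A$ are $X$-invariant, since in the cone the $x$-component of $X$ is radial and vanishes where $\vartheta$ varies, and $\eta_4$ vanishes where the discs move. Near $x=0$ both $r^\kappa$ and $g^0_B-g^0_A$ satisfy $Xf=f$, so the added terms do too; moreover they vanish to order $\kappa$ along $x=0$. Elsewhere in the cone $\bB$ branches only at the ends of the intervals $J_j$, say at $q=\frac14$. For $x\ne0$ and $q$ slightly larger than $\frac14$, the added terms are those over $J$ plus terms of the form $\vartheta\beta_{AB}(q-\frac14)^\kappa\cdot\mathrm{const}$. The latter also satisfy $Xf=f$.
\end{proof}

Consider two sheets with agreement set $R$. Let $\Delta g$ and $\Delta c$ be the differences (first minus second) of $g$ and $c$ on them, and put
$$\Phi_\pm=|\Delta g|\pm\Delta c .$$
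Where $\Delta g\neq0$, the function $\langle y,\Delta g\rangle+\Delta c$ is critical in $y$ exactly at $y=\pm\Delta g/|\Delta g|$, with values $\pm\Phi_\pm$. Hence
\begin{equation}\label{eq:crit}
\text{its critical points correspond to those of $\Phi_+$ and those of $\Phi_-$.}
\end{equation}
Let $C\subset R$ be the set of points $(v,q)$ such that the two sheets induce a corner pair $\{A,B\}$ on $\sigma_v\times K$, where $K\ni q$. By Corollary \ref{cor:pairs}, $C$ is a union of lines and closed intervals, whose endpoints are endpoints of the $J_j$. If $A$ is the label of the first sheet, write $o_-(q)=o_A$ and $o_+(q)=o_B$. These unit vectors are smooth along $C$ and constant near each $J_j$, and we extend them as constants slightly beyond the ends of $C$.

\begin{prop}\label{prop:signs}
If $\epsilon$ is small enough, the agreement set $R$ of any two sheets has a neighbourhood $O$ such that the following holds on $O\setminus R$, for either sign.
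\begin{enumerate}
\item $\Delta g\ne0$ and $X\Phi_\pm=\Phi_\pm$.
\item $\Phi_\pm(v+ro_\pm(q),q)<0$ for $(v,q)\in C$ and small $r>0$.
\item Every point with $\Phi_\pm\le0$ has the form $(v+r\hat x,q)$, with $\hat x\in\mathbb D$, $r$ small and $(v,q)$ in or near $C$.
\item Suppose that $\Phi_\pm=0$ at such a point. If $(v,q)\in C$, then $\hat x\neq o_\pm(q)$ and $\Phi_\pm$ has positive derivative as $\hat x$ moves away from $o_\pm(q)$ along a great circle. If $(v,q)\notin C$, then $\Phi_\pm$ has positive derivative as $q$ moves away from $C$.
\end{enumerate}
In particular $\Phi_\pm$ has no critical point on $O\setminus R$.
\end{prop}
\begin{proof}
Admissibility gives $X\Delta g=\Delta g$ and $X\Delta c=\Delta c$ near $R$. Outside the cones $\Delta c=0$ and $\Delta g\ne0$, so only the cones matter, say the cone at $0$. There, a point outside $R$ but close to it falls under one of the following cases.

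\emph{Case 1: $K(q)=J_j$ and the sheets agree on $\sigma\times J_j$.} Then $\Delta c=0$. If $A$ is the label of the first sheet on the cell containing the point, then $\mathbf e_A$ has a positive coefficient in $g$ on the first sheet and does not appear on the second. So $\Phi_\pm>0$.

In the other cases $r$ is small, and the sheets agree on $0\times K(q)$ but have different labels $A,B$ on $\sigma\times K(q)$. At most one corner pair over their common label has $\hat x$ in its disc; we call it active.

\emph{Case 2: $\{A,B\}$ is not active.} One of the two labels, say $A$, is not a member of the active pair. The coefficient of $\mathbf e_A$ and \eqref{eq:bounds} give $|\Delta g|\ge a_0r^\kappa$. For small $\epsilon$ this exceeds $|\Delta c|$, so $\Phi_\pm>0$.

\emph{Case 3: $\{A,B\}$ is active.} The coefficient of $\mathbf e_A$ in $\Delta g$ is $(1-\beta_{AB})b_{\sigma\times K(q)}>0$. The inequality $\Phi_\pm\le0$ is possible only on the support of the bump centred at $o_\pm$, where $\beta_{AB}=1-\epsilon$. If $(0,q)\in C$, the labels $A',B'$ of the cell containing the point form a corner pair, and on that support
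$$\Phi_\pm=\epsilon r^\kappa\big(n_{A'B'}-\gamma(\operatorname{dist}(\hat x,o_\pm))\big).$$
Then (2) and (4) follow from \eqref{eq:bounds} and the choice of $\gamma$.

If $(0,q)\notin C$, then $K(q)=J_j$, the distance $\delta$ from $q$ to $J_j$ is positive, and $A',B'$ do not form a corner pair. The coefficient of $\mathbf e_{A'}$ gives $|\Delta g|\ge\frac12\smin(|x_1|,|x_2|,|x_3|,\delta)^\kappa$. For small $\epsilon$, therefore, $\Phi_\pm\le0$ forces $\delta<\frac12\min|x_i|$. In that range
$$\Delta g=\epsilon\,(g^0_A-g^0_B)(x)+\delta^\kappa\mathbf e,$$
where $\mathbf e$ is a nonzero constant vector orthogonal to the first term, and $\Delta c$ does not depend on $q$. This proves (4).

Finally, at a critical point $\Phi_\pm=X\Phi_\pm=0$, which (4) excludes.
\end{proof}

Only finitely many local configurations occur, so one $\epsilon$ works for all pairs of sheets. We fix it and define $z=\langle y,g\rangle+c$. Note that $z$ is independent of $q$ over each $J_j$.

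\section{Separating two sheets}\label{sec:two}
Let $a$, $\Gamma$ and $G$ be as in Lemma \ref{lem:periodic}. The sheet $a$ defines a map from the torus $\mathbb T=\R^4/\Gamma$ to $\bB$, and we pull $z$ back to $\mathbb T\times S^m$. For $u\in G\setminus\{0\}$ put
$$h_u(b,y)=z(b,y)-z(b+u,y),$$
and let $R_u\subset\mathbb T$ be the set where $b$ and $b+u$ have the same image in $\bB$.

\begin{prop}\label{prop:two}
There are a neighbourhood $O_u$ of $R_u$ and arbitrarily $C^1$-small $C^1$ functions $\delta_u$ on $\mathbb T\times S^m$, independent of $q$ over each $J_j$, such that $h_u+\delta_u$ has no critical point on $O_u\times S^m$.
\end{prop}
\begin{proof}
Let $O_u$ be given by Proposition \ref{prop:signs}. We treat one component $R$ of $R_u$ at a time, working in $\R^4$ with the point $v_0$ of Lemma \ref{lem:periodic} at the origin. If $R$ is periodic in $q$, so is everything below. By that lemma, $C\cap R=R\cap\{x=0\}$. All the functions we introduce will be independent of $q$ over each $J_j$.

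\emph{Step 1: a neighbourhood of $R$.} Let $\nu$ be smooth, zero on $(-\infty,0]$, with $\nu'>0$ on $(0,\delta_0)$ and $\nu=1$ on $[\delta_0,\infty)$, for a small $\delta_0$. Define
$$H=\sum_{(v,j)}\nu(\tfrac34-|q-j|)\prod_{i:\,v_i>0}\nu(x_i-v_i+1),\qquad \Xi=H+\sum_i\min(x_i,0)^2 .$$
The sum is over the $(v,j)$ with $v\times J_j\not\subset R$ and $v$ in a fixed large box $[0,l']^3$. By Lemma \ref{lem:periodic}, the $C^1$ function $\Xi$ vanishes exactly on $R$. Every factor in $H$ is nondecreasing along $X$, and has positive derivative where it lies in $(0,1)$. Hence $X\Xi>0$ where $\Xi$ is small and positive. So $\mathcal N=\{\Xi\le\delta_1\}$, for small $\delta_1>0$, is a neighbourhood of $R$ in $O_u$ along whose boundary $X$ points outwards.

We record two properties. First, $\partial_{x_i}\Xi\ge0$ if $x_i\ge0$ and $\partial_{x_i}\Xi\le0$ if $x_i\le0$. Second, on the part of $\mathcal N$ in the negative octant we have $\Xi=|x|^2+H(q)$, where $H(q)=0$ if $(0,q)\in C$, and otherwise $H$ has positive derivative as $q$ moves away from $C$.

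\emph{Step 2: a function on $\mathcal N$.} Put $\psi_\pm=1-\langle x,o_\pm(q)\rangle$. It is positive near $\mathcal N$ and has $\partial_{x_i}\psi_\pm>0$ for all $i$. Dropping the sign from the notation, we claim:
\begin{itemize}
\item[(i)] $\Phi\cdot X\psi>0$ at every critical point of $\psi|_{\partial\mathcal N}$;
\item[(ii)] at every zero of $\Phi$ on $\partial\mathcal N$, some vector tangent to $\partial\mathcal N$ has $d\Phi>0$ and $d\psi>0$.
\end{itemize}
For (i), write $d\psi=\varrho\, d\Xi$, so that $X\psi$ has the sign of $\varrho\neq0$. If $\varrho>0$, all $x_i$ are positive, and $\Phi>0$ by Proposition \ref{prop:signs}(3). If $\varrho<0$, all $x_i$ are negative and $x$ is a positive multiple of $o(q)$. Moreover $(0,q)\in C$, since otherwise $\partial_q\Xi\ne0=\partial_q\psi$. So $\Phi<0$ by Proposition \ref{prop:signs}(2).

For (ii) we use Proposition \ref{prop:signs}(4). If $(0,q)\in C$, move $\hat x$ away from $o(q)$. Otherwise let $\delta$ be the distance from $q$ to $C$. Near the point $X=\mu(r\partial_r+\delta\partial_\delta)$, so $X\Phi=0$ and $\partial_\delta\Phi>0$ give $\partial_r\Phi<0$. Also $\partial_r\psi<0$ and $\partial_\delta\psi=0$. Thus the tangent vector $\partial_\delta-(\partial_\delta H/2r)\partial_r$ is as required.

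\emph{Step 3: gluing.} Use the flow of $X$ to parametrise a short outer collar of $\mathcal N$ by $\partial\mathcal N\times[0,s_1]$. There $\Phi=e^s\varphi$ with $\varphi=\Phi|_{\partial\mathcal N}$. Let $\tau$ vanish on $\mathcal N$, equal $e^{-1/s}$ for small $s>0$, be nondecreasing in $s$, and equal $1$ for $s\ge s_1/2$. Let $\chi_1\ge0$ equal $1$ on $\mathcal N$ and for $s\le s_1/2$, and vanish near $s=s_1$. Set
$$\widetilde\Phi=\tau\Phi+\epsilon'\chi_1\psi .$$
We show that $\widetilde\Phi$ has no critical point when $\epsilon'>0$ is small. It has none in $\mathcal N$, and $\tau\Phi$ has none for $s>0$. So if there were critical points for a sequence $\epsilon'\to0$, a subsequence would converge to a point of $\partial\mathcal N$ from outside. With $\varrho=\tau e^s/\epsilon'$ they would satisfy
$$d_{\partial\mathcal N}\psi+\varrho\,d\varphi=0,\qquad X\psi+\varrho\,(1+s^{-2})\,\varphi=0 .$$
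If $\varrho\to0$ along a subsequence, the limit is a critical point of $\psi|_{\partial\mathcal N}$ with $\varphi\cdot X\psi\le0$, against (i). Otherwise the second equation shows that $\varphi=0$ at the limit, and the first contradicts (ii).

\emph{Step 4: conclusion.} The sum $\widetilde\Phi_++\widetilde\Phi_-$ is positive. The vector $\Delta g+\max(\delta_1-\Xi,0)^2\mathbf e_0$ is nowhere zero on the union $\mathcal N'$ of $\mathcal N$ and the collar; let $\hat g$ be its normalisation. Then
$$\tilde h=\tfrac12(\widetilde\Phi_++\widetilde\Phi_-)\langle y,\hat g\rangle+\tfrac12(\widetilde\Phi_+-\widetilde\Phi_-)$$
has no critical point on $\mathcal N'\times S^m$ by \eqref{eq:crit}, and equals $h_u$ near the boundary.

It remains to make the modification small. Let $X^s$ be the flow of $X$, which preserves each $\R^3\times J_j$ and is a product there. Since $Xh_u=h_u$ over $\mathcal N'$, the function $e^{-s}\tilde h\circ X^s$ over $X^{-s}(\mathcal N')$ also equals $h_u$ near the boundary and has no critical point. Its difference from $h_u$ is $e^{-s}(\tilde h-h_u)\circ X^s$, whose $C^1$ norm is $O(e^{-3s/4})$ because $|\nabla X|\le\frac14$. We take this difference, extended by zero, as $\delta_u$.
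\end{proof}

\section{Embedded Lagrangians in the thickened tiling}\label{sec:all}
Let $Y=T^4\times S^m\times S^1$ and $\bK=\bB\times S^m\times S^1$. The differential of $z$ defines a continuous map $\iota\colon\bK\to T^*Y$, which is locally injective by Proposition \ref{prop:signs} and \eqref{eq:crit}. Therefore $\bK$ embeds in a manifold $E$ with a local diffeomorphism $E\to T^*Y$ extending $\iota$.

We recall this classical construction (cf.\ \cite{Gromov}). By compactness there are $\delta,\delta'>0$ such that two points of $\bK$ at distance at most $2\delta$, whose images are at distance at most $2\delta'$, are at distance less than $\delta$. Then $E$ is the set of pairs $(b,p)\in\bK\times T^*Y$ with $\operatorname{dist}(\iota(b),p)<\delta'$, modulo the relation $(b,p)\sim(b',p)$ if $\operatorname{dist}(b,b')<\delta$. We will shrink $E$ around $\bK$ without comment, always independently of $k$.

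By admissibility, $z^\flat=z-Xz$ extends to a smooth function on $E$ which is locally pulled back from $Y$. Writing $p$ for the covector, we give $E$ the form
$$\lambda_E=\lambda_{\mathrm{can}}-d\big(p(X)+z^\flat\big).$$
Its Liouville field $Z$ projects to $X$, and its vertical part for the product metric is
\begin{equation}\label{eq:Z}
Z^{v}=p-p\circ\nabla X-dz^\flat .
\end{equation}
The form $\lambda_E$ vanishes on each sheet $\{p=dz\}$, so $Z$ is tangent to the sheets. Let $\Theta$ be the squared distance to $\bK$ measured inside the cotangent fibres. By \eqref{eq:Z}, the difference of two covectors in one fibre is expanded at rate at least $\frac34$, and so
\begin{equation}\label{eq:Theta}
\Theta\circ Z^{-t}\le e^{-t}\,\Theta\qquad(t\ge0).
\end{equation}

Write $s$ for the momentum conjugate to $q$. Since $z$ is independent of $q$ near $q=0$, a neighbourhood of $\bK_0=\bK\cap\{q=0\}$ in $E$ is a product $P\times D$. Here $P\supset\bK_0$, and $D$ is a small disc about the origin of the $(s,q)$-plane with the form $s\,dq-\mu\,d(sq)$. In this neighbourhood $\bK=\bK_0\times\{s=0\}$.

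Put $Q_0=T^3\times S^m\times S^1$. For $k$ as in Lemma \ref{lem:periodic} we have $\mathbb T\times S^m\times S^1\cong Q_0\times\R/k\Z$.

\begin{prop}\label{prop:all}
For every $k=4^l+1$, $l\ge2$, there is a smooth function $\hat z$ on $\mathbb T\times S^m\times S^1$, arbitrarily $C^1$-close to $z$ and independent of $q$ for $q$ near the integers, such that $d\hat z$ lifts to an embedding of $Q_0\times\R/k\Z$ into $E$.
\end{prop}
\begin{proof}
Let $\theta\in\R/2\pi\Z$ be the coordinate on $S^1$. As $G$ is cyclic, there is an injective homomorphism $u\mapsto\theta_u$ from $G$ to $\R/2\pi\Z$. Choose a smooth $\ell\colon\mathbb T\to\R/2\pi\Z$ with $\ell(b+u)=\ell(b)+\theta_u$, independent of $q$ over each $J_j$; a linear map precomposed with a suitable map of the $q$-axis will do. We use $\theta'=\theta-\ell(b)$ in place of $\theta$.

For $u\ne0$, the critical set of $\cos\theta'-\cos(\theta'-\theta_u)$ is
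$$\Pi_u=\{\theta':2\theta'=\theta_u+\pi\}.$$
These sets are pairwise disjoint and $\Pi_u-\theta_u=\Pi_{-u}$. As $G$ has odd order, we can write $G\setminus\{0\}=G_+\sqcup(-G_+)$. For $u\in G_+$ let $\beta_u$ be a function on the circle which is $1$ near $\Pi_u$ and $0$ near all other $\Pi_{u'}$. With $\delta_u$ from Proposition \ref{prop:two}, put
$$\hat z=z+\epsilon_1\cos\theta'+\sum_{u\in G_+}\beta_u(\theta')\,\delta_u(b,y),$$
where $\epsilon_1$ is small and the $\delta_u$ are much smaller.

Two distinct points with the same image in $Y$ can be written $(b,y,\theta)$ and $(b+u,y,\theta)$ with $u\in G_+$. If $b\notin O_u$, their images in $\bK$ are a definite distance apart, so they remain distinct after a small perturbation. If $b\in O_u$, it suffices to show that
$$\hat h_u=\hat z(b,y,\theta)-\hat z(b+u,y,\theta)$$
is not critical there. For $\theta'$ in a fixed neighbourhood of $\Pi_u$, it is the sum of $h_u+\delta_u$ and a function of $\theta'$, so it has no critical point by Proposition \ref{prop:two}. Outside that neighbourhood $\partial_{\theta'}\hat h_u\ne0$, because the cosine terms dominate. Finally we smooth $\hat z$, which preserves these open conditions and can be done keeping it independent of $q$ near the integers.
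\end{proof}

\section{The universal Weinstein manifold}\label{sec:U}
Fix $N\ge2$. Choose $s_0>0$ such that $D$ contains the segment $\{q=0,\ 0\le s\le3s_0\}$, and let $\bK^+$ be the union of $\bK$ with the product of $\bK_0$ and this segment. Choose a smooth $\rho\colon\R\to[0,\infty)$ which vanishes for $s\le s_0$ and satisfies $\rho(2s_0)=1$ and $(\rho'(s)/s)'>0$ for $s>s_0$. In particular $\rho$ is convex. On a thin neighbourhood $E^+$ of $\bK^+$ define a smooth function
$$w=\rho(s)+i\rho'(s)q\ \text{ in }P\times D,\qquad w=0\ \text{ elsewhere},$$
and set
$$U^\circ=\Big\{(\xi_1,\dots,\xi_N)\in(E^+)^N:\sum_iw(\xi_i)=1\Big\},\qquad\bK_U=U^\circ\cap(\bK^+)^N .$$
The set $\bK_U$ is compact. One may recognise in $U^\circ$ a model for the hypersurface of a product of Weinstein pairs \cite[Section 3.2]{Eliashberg}. Weinstein neighbourhoods of singular Lagrangians are studied in general in \cite{Zimhony}, but here a direct argument is available.

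\begin{prop}\label{prop:U}
Near $\bK_U$ the set $U^\circ$ is a symplectic submanifold with stably trivial tangent bundle. It contains a Liouville domain $U_0$ with $\bK_U$ in its interior, which is homotopic to a Weinstein domain.
\end{prop}
\begin{proof}
At a point of $\bK_U$, let $S$ be the nonempty set of indices for which $\xi_i\in P\times D$ and $s_i>s_0/2$. Near that point
\begin{equation}\label{eq:chart}
U^\circ=E^{N-|S|}\times P^{S}\times T\Delta,\qquad\Delta=\Big\{s\in\R^S:\sum\rho(s_i)=1\Big\},
\end{equation}
with $q=(q_i)_{i\in S}$ as the tangent vector. The form on the last factor is $-q\cdot ds+(1-\mu)\,d(s\cdot q)$, so $U^\circ$ is symplectic. Its normal bundle is trivial, and $TE$ is stably trivial because $Y$ is stably parallelisable. Hence $TU^\circ$ is stably trivial.

The Liouville field $Z_U$ is a product in \eqref{eq:chart}. On $T\Delta$ it has the form \eqref{eq:Z}, with $z^\flat=0$ and with $X$ replaced by $(1-\mu)s^\top$, where $s^\top$ is the tangential part of the position vector. The hypersurface $\Delta$ is convex and $s$ points out of it, so $\nabla s^\top\le\operatorname{Id}$. Therefore
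\begin{equation}\label{eq:leg}
Z_U|q|^2\ge2\mu|q|^2,\qquad Z_U|s|^2=2(1-\mu)|s^\top|^2 .
\end{equation}

On $P\times D$ we have $\Theta=\Theta_P+s^2$. Replace $s^2$ by $\min(s^2,q^2)$ where $s\ge0$; this gives a continuous function on $E^+$. Let $\Theta_U$ be its sum over the $N$ factors. Near $\bK_U$ it vanishes exactly on $\bK_U$. The Liouville field of $D$ is $(1-\mu)s\partial_s+\mu q\partial_q$, so \eqref{eq:Theta} and \eqref{eq:leg} give $\Theta_U\circ Z_U^{-t}\le e^{-2\mu t}\Theta_U$. Hence $\int_0^1\Theta_U\circ Z_U^{-t}dt$ has positive derivative $\Theta_U-\Theta_U\circ Z_U^{-1}$ along $Z_U$ away from $\bK_U$. After replacing $\Theta_U$ in the integral by a $C^0$-close smooth function, a small sublevel set is the required Liouville domain $U_0$.

To obtain a Weinstein structure we perturb $X$ to a vector field $X'$ on $Y$. Replace $\chi$ by $\chi$ plus a small positive constant. Perturb $\eta_4$, away from $D$, to an odd function with simple zeros. Add a small Morse gradient on $S^m\times S^1$. Then $X'$ is $C^1$-close to $X$ and has nondegenerate zeros. It is gradient-like for a Morse function $\phi_0$ which is the sum of a function of the other variables and a function of $q$, the latter equal to $q^2$ on $D$.

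Let $Z'$ be the Liouville field of $\lambda_E-d(p(X'-X))$. It is given by \eqref{eq:Z} with $X'$ in place of $X$. Differentiating that formula, we get
$$Z'|Z'^{v}|^2\ge|Z'^{v}|^2-\mathrm{const}\cdot|X'|\,|Z'^{v}|.$$
So for small $\epsilon_2>0$ the function $\phi=\phi_0+\epsilon_2|Z'^{v}|^2$ satisfies the Lyapunov inequality $d\phi(Z')\ge\delta(|Z'|^2+|d\phi|^2)$ for some $\delta>0$. The zeros of $Z'$ are nondegenerate, and on $P\times D$ we have $\phi=\phi_P+q^2+\epsilon_2(1-\mu)^2s^2$.

The perturbation changes the Liouville form of $U_0$ by a small exact form, and leaves the factor $T\Delta$ in \eqref{eq:chart} unchanged. By \eqref{eq:leg}, $\sum_i\phi(\xi_i)$ is a Lyapunov function for the new Liouville field. At a critical point of $|s|^2/2$ on $\Delta$ all $\rho'(s_i)/s_i$ are equal and positive, and the Hessian is the restriction of the negative definite matrix $\operatorname{diag}(1-s_i\rho''(s_i)/\rho'(s_i))$. Hence all zeros are nondegenerate and the Lyapunov function is Morse. Increasing it along the flow in a collar makes it constant on $\partial U_0$.
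\end{proof}

We denote by $U$ the completion of $U_0$. It depends on $N$ only.

\section{Fermat hypersurfaces}\label{sec:fermat}
We first show that $U$ contains the stabilised Fermat hypersurfaces of all even degrees. The description of their skeleton goes back to Pham \cite{Pham}.

\begin{prop}\label{prop:fermatU}
For every even $k\ge4$ there is an exact embedding of $M_k^N\times T^*Q_0^N$ into $U$.
\end{prop}
\begin{proof}
Let $\Sigma=\{z\in\C:z^k\ge0\}$ be the star with $k$ arms. For a complex function $f$ defined near $\Sigma$, write $M(f)=\{\sum_if(z_i)=1\}$.

\emph{Step 1: the skeleton.} At a critical point of $|z|^2$ on $M_k^N$ we have $|z_i|^2=|z|^2z_i^k$. So the point lies in $\Sigma^N$ and its nonzero coordinates, say $d$ of them, have equal moduli. The Hessian is negative definite on the $d-1$ tangent directions which vary those moduli. It is positive definite on $i$ times these directions, by plurisubharmonicity, and on the directions of the vanishing coordinates, because $k>2$. By symmetry there are no cross terms. Thus the Liouville field is a Morse gradient, and each stable manifold lies in one of the Lagrangian spheres $M_k^N\cap(\zeta_1\R\times\dots\times\zeta_N\R)$, where $\zeta_i^k=1$.

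Let $f_0(z)=\chi_0(|z|/\delta)z^k$, where $\chi_0$ is nondecreasing, zero near $0$ and equal to $1$ on $[1,\infty)$. As $\delta\to0$ we have $f_0\to z^k$ in $C^2$. For small $\delta$, the intersection of $M(f_0)$ with a large ball is a Liouville domain homotopic to that of $M_k^N$, with a $C^1$-close Liouville field. This field is again gradient-like, with nearby hyperbolic zeros of the same indices. The spheres $M(f_0)\cap\prod\zeta_i\R$ are invariant, because the Liouville form vanishes on them. The zeros of the restricted fields persist as well, so these spheres still contain the zeros and their stable manifolds. Hence the skeleton of $M(f_0)$ lies in $\Sigma^N$.

\emph{Step 2: changing the equation.} Near the arm through a root of unity $\zeta$ write $z=\zeta(s+iq)$. Put $f_1=\rho(s)+i\rho'(s)q$, which vanishes near the origin, and $f_t=(1-t)f_0+tf_1$. On the arms $f_t$ is real and $df_t=a\,ds+i\,b\,dq$, where $a,b\ge0$ and both are positive wherever $f_t>0$. So $M(f_t)$ is a symplectic submanifold near the compact set $M(f_t)\cap\Sigma^N$. Along this set the parallel transport is a multiple of $\sum_ib(z_i)\partial_{s_i}$. It is tangent to the arms and does not move coordinates close to $0$, so it preserves $\Sigma^N$. By (L3), a neighbourhood of $M(f_0)\cap\Sigma^N$ in $M(f_0)$ is exact symplectomorphic to a neighbourhood of $M(f_1)\cap\Sigma^N$ in $M(f_1)$.

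\emph{Step 3: embedding the star.} Apply Proposition \ref{prop:all} with some $k'=4^l+1\ge k$. Adding covectors to $d\hat z$ gives an exact embedding into $E$ of a neighbourhood of the zero section of $T^*Q_0\times T^*(\R/k'\Z)$. For $q$ near an integer it is the product of an embedding into $P$ with the inclusion of the $(s,q)$-coordinates into $D$, and the $k'$ copies of $Q_0$ in $P$ are disjoint. It therefore extends to an exact embedding of a neighbourhood of the product of $Q_0$ with the comb
$$\{s=0\}\cup\{q\in\Z,\ 0\le s\le3s_0\}\subset T^*(\R/k'\Z).$$

Any neighbourhood of the comb contains a star with $k$ arms ending along $k$ of the teeth. So a neighbourhood of $\Sigma\cap\{|z|\le2s_0\}$ embeds symplectically into it, in such a way that the parts $s\ge s_0/2$ of the arms go to teeth by the identity in the coordinates $(s,q)$, and the rest goes to $\{s<s_0\}$. This embedding is exact, since its source is simply connected.

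Composing, we obtain an exact embedding $\jmath$ into $E^+$ of a neighbourhood of $Q_0\times(\Sigma\cap\{|z|\le2s_0\})$ in $T^*Q_0\times\C$, with $w\circ\jmath=f_1$. Then $\jmath^N$ restricts to an exact embedding into $U^\circ$ of a neighbourhood of $Q_0^N\times(M(f_1)\cap\Sigma^N)$ in $T^*Q_0^N\times M(f_1)$. If $\hat z$ is close enough to $z$ and the star to the comb, the image is close to $\bK_U$ and hence lies in $U_0$. Steps 1 and 2, together with (L1) and (L2), finish the proof.
\end{proof}

The last ingredient is an approximation argument of a familiar kind; compare \cite{Gayet} for Lagrangians in hypersurfaces of high degree.

\begin{prop}\label{prop:approx}
If $V$ is a Weinstein manifold of dimension $2n$ with stably trivial tangent bundle, then $V\times T^*S^n$ has an exact embedding into $M_k^{2n+1}$ for all large $k$.
\end{prop}
\begin{proof}
Every Weinstein domain is homotopic to a Stein domain \cite[Theorem 1.1(a)]{CE}. So we may assume that $V$ is the completion of a sublevel set $V_0$ of an exhausting strictly plurisubharmonic function $\psi$ on a Stein manifold $W$ which retracts onto $V_0$. We use classical Stein theory, for which see \cite{Forstneric}.

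Embed $W$ properly in $\C^{2n+1}$; then $V_0$ is polynomially convex. The normal bundle is stably trivial of rank $n+1$ over a complex of dimension at most $n$. It is therefore trivial, and holomorphically so by the Oka-Grauert principle. By Cartan's Theorem B there are entire functions $F_0,\dots,F_n$ vanishing on $W$ whose differentials frame the conormal bundle. If $\pi$ is a holomorphic retraction of a neighbourhood onto $W$, then $(\pi,F)$ is a biholomorphism from a neighbourhood of $V_0$ to an open subset of $W\times\C^{n+1}$.

There is a strictly plurisubharmonic function $\Psi$ on $\C^{2n+1}$ equal to $\psi\circ\pi+|F|^2$ near $V_0$ and to $c_1|z|^2-c_2$ outside a compact set. Indeed, polynomial convexity provides a smooth plurisubharmonic exhaustion which vanishes near $V_0$ and is strictly plurisubharmonic outside a prescribed neighbourhood. Add a large multiple of it to a cut-off of $\psi\circ\pi+|F|^2$, and take a regularised maximum with $c_1|z|^2-c_2$ on a large ball.

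Fix a small $\epsilon>0$ and give $\{\sum F_j^2=\epsilon\}$ the form $-d^c\Psi$. Near $V_0$ this hypersurface is the product of $W$ with a complex quadric, and the form of the quadric vanishes on its real sphere. So the hypersurface contains an exact copy of a neighbourhood of $V_0\times S^n\subset V\times T^*S^n$.

For all large $k$, approximate $\sum F_j^2-\epsilon$ on a large ball by a polynomial of degree $k$ whose projective zero set is smooth and transverse to the hyperplane at infinity. By (L3), its affine zero set still contains an exact copy of a neighbourhood of $V_0\times S^n$. Now deform $\Psi$ linearly to $c_1|z|^2-c_2$, and then deform the polynomial to $\sum z_i^k-1$ inside the connected space of polynomials with the stated properties. A large sphere is transverse to all the zero sets along the path, so we get a homotopy of Liouville domains. We conclude by (L1) and (L2).
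\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $U$ be the manifold of Section \ref{sec:U} for $N=2n+1$. By Proposition \ref{prop:approx}, $V\times T^*S^n$ embeds into $M_k^N$ for some even $k\ge4$. By Proposition \ref{prop:fermatU}, $M_k^N\times T^*Q_0^N$ embeds into $U$. So the theorem holds with $Q=S^n\times Q_0^N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fermat}]
Let $2d=\dim U$. Proposition \ref{prop:approx}, applied once to $U$ itself, embeds $U\times T^*S^d$ into one Fermat hypersurface. Replace $Q$ by $Q\times S^d$.
\end{proof}

\section{Proof of Corollary \ref{cor:main}}\label{sec:cor}
For (1), apply Theorem \ref{thm:fermat} to $V=T^*L$. If $n\ge4$, a presentation complex of $\pi$ embeds in $\R^{n+1}$, and the boundary of a regular neighbourhood is a stably parallelisable $n$-manifold with fundamental group $\pi$.

For (2), let $V_i$ be the module associated in \cite{CDG} to the image of $L_i\times Q$ in $M$, perturbed to be transverse to the cocores. By the integrated maximum principle, the Floer cohomology of closed exact Lagrangians in a Liouville subdomain is the same in the subdomain as in the ambient manifold. The claim follows from the K\"unneth formula and \eqref{eq:CDG}.

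For (3), let $2d=\dim M$ and take $V=S\times T^*T^{n-1}$, where $S$ is a once-punctured surface with $b_1(S)>b_d(M)$. The homomorphism
$$H_1(S;\Z)\to H_d(M;\Z),\qquad[\gamma]\mapsto[\gamma\times T^{n-1}\times Q]$$
has a nonzero kernel. The kernel contains a primitive class, because $H_d(M;\Z)$ is torsion-free. Represent this class by a nonseparating simple closed curve $\gamma$. Both sides of $\gamma$ can be pushed into the end of $S$, which has infinite area, so we can isotope $\gamma$ to be exact. Then $L=\gamma\times T^{n-1}\times Q$ is a connected null-homologous exact Lagrangian in $M$. If $L$ were regular, $M$ would be obtained from a neighbourhood of $L$ by attaching handles of index at most $d$, and $H_d(L)\to H_d(M)$ would be injective. \qed

\begin{thebibliography}{99}
\bibitem{CDG} B.~Chantraine, G.~Dimitroglou Rizell and P.~Ghiggini, \emph{Representations of the Chekanov-Eliashberg algebra from closed exact Lagrangians I}, arXiv:2508.20964.
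\bibitem{CE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.
\bibitem{Eliashberg} Y.~Eliashberg, \emph{Weinstein manifolds revisited}, arXiv:1707.03442.
\bibitem{EGL} Y.~Eliashberg, S.~Ganatra and O.~Lazarev, \emph{Flexible Lagrangians}, Int. Math. Res. Not. (2020), 2408--2435.
\bibitem{Forstneric} F.~Forstneri\v c, \emph{Stein manifolds and holomorphic mappings}, 2nd edition, Springer, 2017.
\bibitem{GS} S.~Ganatra and K.~Siegel, \emph{On the embedding complexity of Liouville manifolds}, arXiv:2012.04627.
\bibitem{Gayet} D.~Gayet, \emph{Systoles and Lagrangians of random complex algebraic hypersurfaces}, J. Eur. Math. Soc.
\bibitem{Gromov} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.
\bibitem{Higman} G.~Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961), 455--475.
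\bibitem{Lazarev} O.~Lazarev, \emph{Maximal contact and symplectic structures}, arXiv:1810.11728.
\bibitem{Ledrappier} F.~Ledrappier, \emph{Un champ markovien peut \^etre d'entropie nulle et m\'elangeant}, C. R. Acad. Sci. Paris S\'er. A 287 (1978), 561--563.
\bibitem{OAI} OpenAI, \emph{A counterexample to the nearby Lagrangian conjecture}, preprint, github.com/openai/math, 2026.
\bibitem{Pham} F.~Pham, \emph{Formules de Picard-Lefschetz g\'en\'eralis\'ees et ramification des int\'egrales}, Bull. Soc. Math. France 93 (1965), 333--367.
\bibitem{Seidel} P.~Seidel, \emph{Disjoinable Lagrangian spheres and dilations}, arXiv:1307.4819.
\bibitem{Zimhony} Y.~Zimhony, \emph{Stratified subspaces as Lagrangian skeleta}, arXiv:2612.38627.
\end{thebibliography}
\end{document}
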